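\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,stmaryrd}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{hyp}[theo]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Weak order $1/2$ for SPDEs with Lipschitz diffusion coefficient and for the stochastic Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear implicit Euler scheme for a parabolic SPDE with a Burgers type drift and multiplicative space-time white noise. For bounded coefficients with three bounded derivatives, Br\'ehier and Debussche proved that the weak error is $O(\tau^{1/2-\varepsilon})$, where $\tau$ is the time step. We obtain $O(\tau^{1/2}|\log\tau|)$ for coefficients which are only Lipschitz continuous, with no boundedness or nondegeneracy condition. With a power of the logarithm, the bound extends to the Burgers and Allen--Cahn nonlinearities. The proof couples the scheme with an exact solution driven by a modified noise.
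\end{abstract}

\maketitle

\section{Introduction}

The weak order of a numerical scheme measures how well it approximates the law of a stochastic equation. It is usually twice the strong order, and the usual proof expands the error along the solution of the Kolmogorov equation. That solution is differentiated several times, so the coefficients have to be much smoother than well-posedness requires. We show that this extra smoothness is not needed for scalar equations driven by space-time white noise.

We consider, on $(0,1)$ with homogeneous Dirichlet conditions,
\begin{equation}\label{spde}
dX=AX\,dt+G(X)\,dt+\sigma(X)\,dW,\qquad X(0)=x.
\end{equation}
Here $A=\partial_{\xi\xi}$, $G(X)=F_1(X)+\partial_\xi F_2(X)$, the functions $F_1,F_2,\sigma:\R\to\R$ act pointwise, and $W$ is a cylindrical Wiener process on $L^2(0,1)$. With $\tau=T/N$, $t_n=n\tau$ and $S=(I-\tau A)^{-1}$, the scheme is
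\begin{equation}\label{scheme}
X_{n+1}=SX_n+\tau SG(X_n)+S\sigma(X_n)\bigl(W(t_{n+1})-W(t_n)\bigr),\qquad X_0=x.
\end{equation}

Its strong order is $\frac14$, see \cite{P}. Debussche \cite{D} obtained every weak order below $\frac12$ under a restrictive condition on the second derivative of the diffusion coefficient. Br\'ehier and Debussche removed that condition. Their result \cite[Theorem~4.6]{BD} is
\begin{equation}\label{BD}
|\E\varphi(X(T))-\E\varphi(X_N)|\le C_\varepsilon\tau^{1/2-\varepsilon}
\end{equation}
for $F_1,F_2,\sigma\in C^3_b(\R)$ and test functions with three derivatives. When $F_2=0$, related bounds under stronger smoothness assumptions are proved in \cite{JK,HJK}. Coefficients of polynomial growth are left open in \cite{BD}. For the Burgers equation, weak rates have since been proved for spatial discretizations with additive noise, of trace class \cite{BCM,LXZ} or white and rougher \cite{ZZC1}. The Allen--Cahn equation with $\sigma\in C^3_b$ and trace class noise is treated in \cite{ZZC2}.

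\medskip

Our first contribution, Theorem~\ref{th:weak}, replaces the right-hand side of \eqref{BD} by $C\tau^{1/2}\log N$, and assumes only that $F_1,F_2,\sigma$ and $D\varphi$ are Lipschitz continuous. The coefficients may be unbounded and $\sigma$ may vanish. If $D\varphi$ is only $\theta$-H\"older with $\theta<1$, we get the optimal bound $C\tau^{(1+\theta)/4}$. Our second contribution, Theorem~\ref{th:burgers}, gives the bound $C\tau^{1/2}(\log N)^c$ for a class of drifts containing $F_2(z)=z^2$ and $F_1(z)=z-z^3$, with any bounded Lipschitz $\sigma$. We know of no earlier weak rate above the strong order in either setting.

The gradient estimate for the Kolmogorov equation on which \cite{BD} relies is false for Lipschitz coefficients (Proposition~\ref{pr:kolm}). We construct instead a second white noise, such that the exact solution it drives stays within $\tau^{1/2}\log N$ of a process $Y$ built from the scheme.

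\medskip

Several ingredients come from earlier work. The process $Y$ is the semilinear integrated counterpart of \cite{JK,HJK}. Freezing a rough coefficient to get a conditionally Gaussian variable is the device of \cite{FP}. Our telescoping of conditional expectations is in the spirit of stochastic sewing \cite{Le} and of its numerical applications \cite{BDG,DGK}. Rotating the noise to improve an approximation appears in finite dimension in \cite{CMT}. Weighted Haar bases are classical \cite{CJS}. The closest use of them is by Han \cite{Han}, who proves uniqueness in law for uniformly nondegenerate H\"older $\sigma$. He couples stochastic heat equations through a weighted Haar factorization of the noise and exploits spatial cancellation in the difference of the covariances. The step specific to this article is Proposition~\ref{pr:dec}. It writes the error in any Lipschitz coefficient as $\sigma(Y)$ times an oscillating field, with bounds that remain uniform near the zeros of $\sigma$.

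One question remains. The order $\frac12$ cannot be improved (Proposition~\ref{pr:lower}), but we have not been able to remove the logarithm, and we do not know whether it is necessary.

\medskip

Sections~\ref{s:set} and~\ref{s:ass} contain the notation and the assumptions. The results are stated in Section~\ref{s:res} and proved in Sections~\ref{s:coup} to~\ref{s:opt}.

\section{Setting}\label{s:set}

We fix $T>0$ and $q\in[2,\infty)$, and $m\in[q,\infty)$ is an arbitrary moment exponent. Constants $c,C$ may change from line to line and never depend on $N\ge2$. We set
\[
\Lambda=\log N,\qquad n(t)=\lfloor t/\tau\rfloor,\qquad \omega(u)=\frac{\tau}{\tau+u}.
\]
The inner product and norm of $H=L^2(0,1)$ are $\langle\cdot,\cdot\rangle$ and $|\cdot|$. The process $W$ is a cylindrical Wiener process for a filtration $(\F_t)$ satisfying the usual conditions.

\subsection{Norms of random fields}

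For a random field $f$ on $(0,1)$, let $\|f\|_{p,m}$ be the $L^p(0,1)$ norm of $\xi\mapsto\|f(\xi)\|_{L^m(\Omega)}$, and $\|f\|_m=\|f\|_{q,m}$. We use without comment that
\[
(\E|f|_{L^q}^m)^{1/m}\le\|f\|_m,\qquad \|fg\|_m\le\|f\|_{2m}\|g\|_{\infty,2m},\qquad
\Bigl\|\bigl(\textstyle\sum_i f_i^2\bigr)^{1/2}\Bigr\|_m^2\le\sum_i\|f_i\|_m^2 .
\]
The last inequality is Minkowski's, and it also holds for integrals.

An expression containing a space variable outside $(0,1)$ is set to zero. A deterministic kernel $Q(\xi,\eta)$ is identified with its integral operator, and we put $|Q|_*=\int_\R\sup_\xi|Q(\xi,\xi+z)|\,dz$. Then $\|Qf\|_m\le|Q|_*\|f\|_m$, and $Q$ has norm at most $|Q|_*$ on $H$. We write $Q\cdot f$ for the field $Q(\xi,\eta)f(\eta)$.

\subsection{Stochastic integrals}

For a field $\Phi(\xi,\eta)$, inner products and operators act on the variable $\eta$. Set
\[
\mathcal N_m(\Phi)=\bigl\|\xi\mapsto|\Phi(\xi,\cdot)|\bigr\|_m,\qquad
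\br{\Phi}_m^2=\int_\R\|\xi\mapsto\Phi(\xi,\xi+z)\|_m^2\,dz .
\]
Translations of $\eta$ do not increase $\br{\cdot}_m$. The Minkowski and Burkholder--Davis--Gundy (BDG) inequalities give, for progressively measurable integrands,
\begin{equation}\label{bdg}
\mathcal N_m(\Phi)\le\br{\Phi}_m,\qquad
\Bigl\|\int_0^t\langle\Phi_s,dW(s)\rangle\Bigr\|_m^2\le C\int_0^t\mathcal N_m(\Phi_s)^2\,ds .
\end{equation}

\section{Assumptions and properties of the coefficients}\label{s:ass}

\subsection{The operator $A$}

The eigenfunctions of $-A$ are $e_i=\sqrt2\sin(i\pi\,\cdot)$, with eigenvalues $\lambda_i=(i\pi)^2$. Let $p_t$ be the kernel of $e^{tA}$, and $\kappa_t(z)=t(\sqrt t+|z|)^{-3}$. Note that
\[
\int_\R\kappa_t=1,\qquad\int_\R\kappa_t^2=Ct^{-1/2},\qquad\int_\R|z|\kappa_t^2\,dz=C,\qquad
\kappa_s\le\max\bigl(s/t,\sqrt{t/s}\bigr)\kappa_t .
\]
The classical Gaussian bounds imply, for $t>0$, $i\le2$ and $j,l\le1$,
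\begin{equation}\label{heat}
|\partial_t^i\partial_\xi^j\partial_\eta^lp_t(\xi,\eta)|\le Ct^{-i-(j+l)/2}\kappa_t(\xi-\eta).
\end{equation}
Let $\rho(\xi)=\min(\xi,1-\xi)$. Comparison with the Dirichlet kernel of $(\xi-\sqrt u,\xi+\sqrt u)$ and scaling give
\begin{equation}\label{lower}
|p_u(\xi,\cdot)|^2=p_{2u}(\xi,\xi)\ge cu^{-1/2},\qquad u\le\rho(\xi)^2 .
\end{equation}

For $s<t$, let $\bar p_{t,s}$ be the kernel of $S^{n(t)-n(s)}$ if $n(s)<n(t)$, and zero otherwise. Set $d_{t,s}=\bar p_{t,s}-p_{t-s}$.

\begin{lemma}\label{l:ker}
With $u=t-s$,
\[
|d_{t,s}(\xi,\eta)|\le C\omega(u)(\kappa_u+\kappa_{u+\tau})(\xi-\eta),\qquad|\partial_\eta d_{t,s}|_*\le C\omega(u)u^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $n=n(t)-n(s)$, so that $|u-t_n|<\tau$. The case $n=0$ is \eqref{heat}. For $n\ge1$ we have $\bar p_{t,s}=\E p_\Gamma$, where $\Gamma$ is a sum of $n$ independent exponential variables of mean $\tau$. Since $\E\Gamma=t_n$ and $\E\sqrt{t_n/\Gamma}\le C$, we get $\bar p_{t,s}\le C\kappa_{t_n}$ and $|\partial_\eta\bar p_{t,s}|_*\le Ct_n^{-1/2}$. This settles the case $n\le8$.

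For $n>8$, expand $p_\Gamma$ to second order at $t_n$. The linear term has mean zero, so for $l\le1$
\[
|\partial_\eta^l(\E p_\Gamma-p_{t_n})|\le Ct_n^{-2-l/2}\kappa_{t_n}\,\E\bigl[(\Gamma-t_n)^2(1+(t_n/\Gamma)^3)\bigr]\le C\tau t_n^{-1-l/2}\kappa_{t_n}.
\]
The last step uses $\E(\Gamma-t_n)^4\le C(\tau t_n)^2$ and $\E(t_n/\Gamma)^6\le C$. The mean value theorem gives the same bound for $\partial_\eta^l(p_{t_n}-p_u)$.
\end{proof}

\subsection{The nonlinear terms}

We use one of the following two assumptions.

\begin{hyp}\label{a:lip}
The functions $F_1,F_2,\sigma$ are Lipschitz continuous. We denote by $L\ge1$ a bound for their Lipschitz constants and their absolute values at $0$.
\end{hyp}

\begin{hyp}\label{a:burg}
The function $\sigma$ is bounded and Lipschitz continuous. The functions $F_1,F_2$ are locally Lipschitz continuous and, for some $c_0\ge1$ and almost every $z$,
\[
-c_0(1+|z|)^{c_0}\le F_1'(z)\le c_0,\qquad|F_2'(z)|\le c_0(1+|z|).
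\]
\end{hyp}

For a kernel $Q$, put $QG(y)=QF_1(y)-(\partial_\eta Q)F_2(y)$. Solutions of \eqref{spde} are mild solutions:
\begin{equation}\label{mild}
X(t)=e^{tA}x+\int_0^tp_{t-s}G(X(s))\,ds+\int_0^t\langle p_{t-s}\cdot\sigma(X(s)),dW(s)\rangle .
\end{equation}
Suppose that two processes satisfy \eqref{mild} with $e^{tA}x$ replaced by terms whose difference is $f(t)$. Under Assumption~\ref{a:lip}, \eqref{bdg} and \eqref{heat} show that their difference $e$ satisfies
\begin{equation}\label{stab}
\|e(t)\|_m\le\|f(t)\|_m+CL\Bigl(\int_0^t(t-s)^{-1/2}\|e(s)\|_m^2\,ds\Bigr)^{1/2}.
\end{equation}
For $x\in L^q$, Picard iteration therefore gives a unique solution with $\sup_t\|X(t)\|_m<\infty$. Its law does not depend on the choice of the cylindrical Wiener process.

The process $\bar X(t)=X_{n(t)}$ satisfies
\begin{equation}\label{mildX}
\bar X(t)=S^{n(t)}x+\int_0^t\bar p_{t,s}G(\bar X(s))\,ds+\int_0^t\langle\bar p_{t,s}\cdot\sigma(\bar X(s)),dW(s)\rangle .
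\end{equation}
We define the auxiliary process
\begin{equation}\label{Y}
Y(t)=e^{tA}x+\int_0^tp_{t-s}G(\bar X(s))\,ds+\int_0^t\langle p_{t-s}\cdot\sigma(\bar X(s)),dW(s)\rangle .
\end{equation}

\subsection{The test functions}

\begin{hyp}\label{a:phi}
The function $\varphi:L^q\to\R$ is of class $C^1$. For some $\theta\in(0,1]$, $K\ge0$ and $C_\varphi$, in the norm of $(L^q)^*$,
\[
\|D\varphi(y)\|\le C_\varphi(1+|y|_{L^q})^K,\qquad
\|D\varphi(y)-D\varphi(y')\|\le C_\varphi(1+|y|_{L^q}+|y'|_{L^q})^K|y-y'|_{L^q}^\theta .
\]
\end{hyp}

The regularized test functions $\varphi(e^{\delta A}\cdot)$ of \cite[Assumption~3.4]{BD} satisfy this with $\theta=1$, uniformly in $\delta$, when $q$ is the larger of the two exponents used there.

\section{Main results}\label{s:res}

\subsection{A coupling of order $1/2$}

\begin{theo}\label{th:coup}
Let Assumption~\ref{a:lip} hold and $x\in L^q$. For every $N\ge2$ there is a cylindrical $(\F_t)$-Wiener process $\widehat W$ such that the solution $\widehat X$ of \eqref{spde} driven by $\widehat W$ satisfies
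\begin{equation}\label{c1}
\|\widehat X(t)-Y(t)\|_m\le C(1+|x|_{L^q})\,\tau^{1/2}(\log N+t^{-1/4}),\qquad0<t\le T.
\end{equation}
Moreover, if $g:\R\to\R$ is $1$-Lipschitz and $|\psi|_{L^\infty}\le1$, then
\begin{equation}\label{c2}
\bigl\|(-A)^{-1/4}(\widehat X(T)-X_N)\bigr\|_{L^m(\Omega;H)}+\bigl\|\langle g(\widehat X(T))-g(X_N),\psi\rangle\bigr\|_{L^m(\Omega)}\le C(1+|x|_{L^q})\,\tau^{1/2}\log N .
\end{equation}
The constant $C$ depends only on $T,L,q,m$.
\end{theo}

In particular, the laws of $X(T)$ and $X_N$ are at Wasserstein distance $O(\tau^{1/2}\log N)$ for the norm $|(-A)^{-1/4}\cdot|$.

\subsection{Weak convergence of the scheme}

\begin{theo}\label{th:weak}
Let Assumptions~\ref{a:lip} and~\ref{a:phi} hold. There is $C=C(T,L,q,K,\theta)$ such that, for all $x\in L^q$ and $N\ge2$,
\[
|\E\varphi(X(T))-\E\varphi(X_N)|\le CC_\varphi(1+|x|_{L^q})^{K+2}
\begin{cases}\tau^{1/2}\log N&\text{if }\theta=1,\\ \tau^{(1+\theta)/4}&\text{if }\theta<1.\end{cases}
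\]
\end{theo}

This contains \eqref{BD}. For superlinear drifts the moments of the scheme need not stay bounded, so we discard very large samples, as in \cite{MT}.

\begin{theo}\label{th:burgers}
Let Assumption~\ref{a:burg} hold and $x\in L^\infty$. Then \eqref{spde} has a unique solution with almost surely bounded paths. If $\varphi$ satisfies Assumption~\ref{a:phi} with $\theta=1$, there are $c,C$ such that, for all $N\ge2$,
\[
\bigl|\E\varphi(X(T))-\E\bigl[\varphi(X_N)\mathbf 1_{|X_N|_{L^q}\le N}\bigr]\bigr|\le C\tau^{1/2}(\log N)^c .
\]
If $\varphi$ is bounded, the indicator function may be omitted.
\end{theo}

\subsection{Optimality, and the Kolmogorov equation}

The powers of $\tau$ above are optimal. The Gaussian example below is of a familiar kind; see \cite{B} for the role of the regularity of $\varphi$.

\begin{propo}\label{pr:lower}
Let $F_1=F_2=0$, $\sigma=1$, $x=0$ and $\theta\in(0,1]$. There are functions $\varphi_N$, satisfying Assumption~\ref{a:phi} uniformly in $N$, such that $\E\varphi_N(X(T))-\E\varphi_N(X_N)\ge c\tau^{(1+\theta)/4}$ with $c>0$. For $\theta=1$ one can take $\varphi_N=|\cdot|^2$.
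\end{propo}

Let $\mathcal P_T\varphi(x)=\E\varphi(X(T))$. In the smooth setting, \cite[Theorem~4.2]{BD} states that, for every $\beta<1$ and for $x$ in bounded sets,
\begin{equation}\label{grad}
|D\mathcal P_T\varphi(x)\cdot h|\le C|(-A)^{-\beta}h|_{L^{2q}}.
\end{equation}

\begin{propo}\label{pr:kolm}
Let $\sigma=\sin$ and $F_2=0$. Assume either that {\rm(a)} $F_1(z)=|z|$ and $\varphi=\langle\cdot,e_1\rangle$, or that {\rm(b)} $F_1=0$ and $\varphi=|\langle\cdot,e_1\rangle|$. Then $\mathcal P_T\varphi(e_n/2)-\mathcal P_T\varphi(0)\ge c\lambda_n^{-1/2}$ for large $n$, with $c>0$.
\end{propo}

By (a), estimate \eqref{grad} fails under Assumption~\ref{a:lip} for every $\beta>\frac12$, even in integrated form. Br\'ehier and Debussche ask whether the constant in \eqref{grad} has to involve more than the first derivative of $\varphi$. Smoothing the absolute value in (b) shows that it does when $\beta>\frac12$.

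\section{Proof of Theorem~\ref{th:coup}}\label{s:coup}

Assumption~\ref{a:lip} is in force. Let $M_m=1+\sup_{t\le T}\|\bar X(t)\|_m$. From \eqref{mildX}, Lemma~\ref{l:ker} and the singular Gronwall lemma,
\begin{equation}\label{mom}
M_m\le C(T,L,q,m)(1+|x|_{L^q}).
\end{equation}
If the coefficients are bounded by $L$, then \eqref{mildX} gives directly $M_m\le|x|_{L^q}+CL$.

In Section~\ref{s:burg} we need constants which are polynomial in $L$. We therefore write $C_L$ for a constant of the form $CL^c$, and $a\lesssim b$ for $a\le C_LM_{m'}b$, where $C,c,m'$ depend only on $T,q,m$.

\subsection{Formal argument}

This subsection is only a guide. Up to $O(\tau^{1/2})$, we have $\bar X-Y=\sigma(Y)Z$, where $Z$ is a Gaussian field of size $\tau^{1/4}$ and correlation length $\tau^{1/2}$. For a Lipschitz function $g$ it follows that $g(\bar X)-g(Y)\approx\sigma(Y)r$, with $r$ of size $\tau^{1/4}$. The field $r$ oscillates, and its spatial averages are about $\tau^{1/2}$. This is enough for the drift. It is not enough for the stochastic integral, because the It\^o isometry ignores the sign of $r$. However, $(1+r)\,dW$ has almost the covariance of a white noise at large scales, so it can be replaced by a new white noise $d\widehat W$.

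\subsection{Estimates for the auxiliary process}

The lemmas of this subsection and of Section~\ref{s:rot} are proved in Section~\ref{s:aux}.

\begin{lemma}\label{l:reg}
For $0\le s\le t\le T$ with $t>0$, and $z\in\R$, we have $\|Y(t)\|_m\lesssim1$ and
\begin{gather}
\|Y(s,\cdot+z)-Y(t)\|_m\lesssim t^{-1/4}(t-s+z^2)^{1/4},\label{r1}\\
\|\bar X(s,\cdot+z)-Y(t)\|_m\lesssim t^{-1/4}(\tau+t-s+z^2)^{1/4},\label{r2}\\
\Bigl\|\bar X(t)-Y(t)-\int_0^t\langle d_{t,s}\cdot\sigma(\bar X(s)),dW(s)\rangle\Bigr\|_m\lesssim\tau^{1/2}+\omega(t).\label{r3}
\end{gather}
\end{lemma}

Fix $t>\tau$, and let $J\ge0$ be the integer such that $\tau<2^{-J}t\le2\tau$. Then $J+2\le C\Lambda$. For $0\le j\le J$ put $h_j=2^{j-J}t$ and $s_j=t-h_j$. By convention, $s_{-1}=t$ and $h_{-1}=\tau$. Define
\begin{gather*}
y_j=e^{(t-s_j)A}Y(s_j),\qquad a_j=\sigma(Y(s_j)),\qquad V_j=\int_{s_j}^t\langle p_{t-s},dW(s)\rangle\qquad(j\ge-1),\\
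Z_j=\int_{s_j}^{s_{j-1}}\langle d_{t,s},dW(s)\rangle,\qquad
\Xi_j=\int_{s_j}^{s_{j-1}}\langle d_{t,s}\cdot\sigma(\bar X(s)),dW(s)\rangle\qquad(j\ge0).
\end{gather*}
Finally let $a=a_{-1}=\sigma(Y(t))$ and $Z=\sum_jZ_j$.

\begin{lemma}\label{l:freeze}
For $0\le j\le J$,
\begin{gather}
\|V_j\|_{\infty,m}\le Ch_j^{1/4},\qquad\|Z_j\|_{\infty,m}\le C\tau h_j^{-3/4},\qquad\|\Xi_j\|_m\lesssim\tau h_j^{-3/4},\label{f1}\\
\|a-a_j\|_m\lesssim t^{-1/4}h_j^{1/4},\qquad\|Y(t)-y_j-a_jV_j\|_m\lesssim t^{-1/4}h_j^{1/2},\label{f2}\\
\|\bar X(t)-Y(t)-aZ\|_m\lesssim t^{-1/4}\tau^{1/2}+\omega(t).\label{f3}
\end{gather}
\end{lemma}

\subsection{A new expression for the error in the coefficients}

\begin{propo}\label{pr:dec}
Let $g:\R\to\R$ be $L$-Lipschitz and $t>\tau$. There are $\F_t$-measurable fields $r_0,\dots,r_J,r_*$, with sum $r$, such that
\begin{gather}
\|g(\bar X(t))-g(Y(t))-ar\|_m\lesssim\Lambda t^{-1/4}\tau^{1/2}+\omega(t),\label{d1}\\
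\|r_j\|_{\infty,m}\le C_L\tau^{1/2}h_j^{-1/4},\qquad\|r_*(\xi)\|_{L^m(\Omega)}\le C_L\tau^{1/2}(\tau+\rho(\xi)^2)^{-1/4}.\label{d2}
\end{gather}
Moreover, if each $\psi_j$ is an $\F_{s_j}$-measurable field, then
\begin{equation}\label{d3}
\Bigl\|\sum_{j=0}^J\langle\psi_j,r_j\rangle\Bigr\|_{L^m(\Omega)}^2\le C_L\tau\sum_{j=0}^J\|\psi_j\|_{2,2m}^2 .
\end{equation}
\end{propo}

\begin{proof}
Fix $\xi$ and omit it from the notation. Let $j_*$ be the largest $j\in\{0,\dots,J\}$ with $h_j\le\rho(\xi)^2$, and $j_*=-1$ if there is none.

\smallskip\noindent\emph{Step 1: comparison of Gaussian laws.}
For $-1\le j\le j_*$, consider the random signed measure of mass zero
\[
\nu_j=\operatorname{Law}(V_j+Z\mid\F_{s_j})-\operatorname{Law}(V_j).
\]
We claim that
\begin{equation}\label{nu}
\Bigl\|\int_\R(1+h_j^{-1/4}|\zeta|)\,|\nu_j|(d\zeta)\Bigr\|_{L^m(\Omega)}\le C(\tau/h_j)^{1/2}.
\end{equation}
For $j=-1$ we have $\nu_{-1}=\delta_Z-\delta_0$, and $\|Z\|_{\infty,m}\le C\tau^{1/4}$ by \eqref{f1}. For $j\ge0$ we have $\nu_j=\mathsf N(z,v')-\mathsf N(0,v)$, where $\mathsf N$ denotes the Gaussian law and
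\[
z=\sum_{i>j}Z_i,\qquad v=\int_{s_j}^t|p_{t-s}(\xi,\cdot)|^2ds,\qquad v'=\int_{s_j}^t|\bar p_{t,s}(\xi,\cdot)|^2ds .
\]
By \eqref{heat} and \eqref{lower}, $v$ is comparable to $h_j^{1/2}$. Lemma~\ref{l:ker} gives $|v'-v|\le C\int_0^\infty\omega(u)u^{-1/2}du\le C\tau^{1/2}$, and \eqref{f1} gives $\|z\|_{L^m(\Omega)}\le C\tau h_j^{-3/4}$. So \eqref{nu} follows from
\[
\int_\R\Bigl(1+\frac{|\zeta|}{\sqrt v}\Bigr)|\mathsf N(z,v')-\mathsf N(0,v)|(d\zeta)\le C\Bigl(\frac{|z|}{\sqrt v}+\frac{|v'-v|}v\Bigr).
\]
To check this, scale to $v=1$. If $|z|+|v'-1|\ge\frac12$, bound the two measures separately. Otherwise differentiate the density in $(z,v')$.

\smallskip\noindent\emph{Step 2: definition of the fields.}
Let $\Psi_j(\zeta)=(g(y_j+a_j\zeta)-g(y_j))/a_j$, with $\Psi_j=0$ if $a_j=0$. This $\F_{s_j}$-measurable function is $L$-Lipschitz, whatever the value of $a_j$. Put $\Theta_j=\Psi_j(V_j+Z)-\Psi_j(V_j)$ and
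\begin{align*}
b_j&=\E[\Theta_j\mid\F_{s_j}]=\int\Psi_j\,d\nu_j&&(-1\le j\le j_*),\\
\tilde b_j&=\E[\Theta_j\mid\F_{s_{j-1}}]=\int\Psi_j(V_j-V_{j-1}+\zeta)\,\nu_{j-1}(d\zeta)&&(0\le j\le j_*).
\end{align*}
The measures have mass zero, so \eqref{nu} bounds both variables by $C_L\tau^{1/2}h_j^{-1/4}$ in $L^m(\Omega)$. Set $r_j=\tilde b_j-b_j$ for $0\le j\le j_*$, and $r_j=0$ for $j>j_*$. Set $r_*=b_{j_*}\mathbf 1_{j_*<J}$. If $j_*<J$, then $h_{j_*}\ge(\tau+\rho(\xi)^2)/4$. This proves \eqref{d2}.

\smallskip\noindent\emph{Step 3: proof of \eqref{d1}.}
By \eqref{f3} we may replace $\bar X(t)$ with $Y(t)+aZ$. Now
\begin{equation}\label{tel}
g(Y(t)+aZ)-g(Y(t))=a_{-1}b_{-1}=\sum_{j=0}^{j_*}(a_{j-1}b_{j-1}-a_j\tilde b_j)+\sum_{j=0}^{j_*}a_jr_j+a_{j_*}b_{j_*}.
\end{equation}
The $j$-th term of the first sum equals
\[
\int\bigl[g(y_{j-1}+a_{j-1}\zeta)-g\bigl(y_j+a_j(V_j-V_{j-1})+a_j\zeta\bigr)\bigr]\,\nu_{j-1}(d\zeta).
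\]
The two arguments of $g$ differ by
\[
(Y(t)-y_j-a_jV_j)-(Y(t)-y_{j-1}-a_{j-1}V_{j-1})+(a_j-a_{j-1})(V_{j-1}-\zeta).
\]
By \eqref{f1}, \eqref{f2} and \eqref{nu}, this term, extended by zero where $j>j_*(\xi)$, has norm $\|\cdot\|_m\lesssim t^{-1/4}\tau^{1/2}$. The same bound holds for $(a-a_j)r_j$, for $(a-a_j)b_j\mathbf 1_{j_*=j}$ and, since $h_J=t$, for $a_Jb_J\mathbf 1_{j_*=J}$. The difference between \eqref{tel} and $ar$ is a sum of at most $C\Lambda$ such terms.

\smallskip\noindent\emph{Step 4: proof of \eqref{d3}.}
Fix a Borel version of $g'$ bounded by $L$. The Clark--Ocone formula for a Lipschitz function of a Wiener integral, applied conditionally on $\F_{s_j}$, gives
\[
r_j(\xi)=\int_{s_j}^{s_{j-1}}\bigl\langle\alpha_s(\xi)p_{t-s}(\xi,\cdot)+\alpha'_s(\xi)d_{t,s}(\xi,\cdot),dW(s)\bigr\rangle,
\]
with
\[
\alpha_s=\E[\Psi_j'(V_j+Z)-\Psi_j'(V_j)\mid\F_s],\qquad\alpha_s'=\E[\Psi_j'(V_j+Z)\mid\F_s].
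\]
Both are set to zero if $j>j_*$. Clearly $|\alpha_s'|\le L$. Conditioning first on $\F_{s_{j-1}}$ gives $|\alpha_s|\le L\,\E[|\nu_{j-1}|(\R)\mid\F_s]$, hence $\|\alpha_s\|_{\infty,m}\le C_L(\tau/h_j)^{1/2}$. Also $|d_{t,s}|_*\le C\tau/h_j$ for $s\in(s_j,s_{j-1})$.

By the stochastic Fubini theorem, $\sum_j\langle\psi_j,r_j\rangle$ is the terminal value of a martingale with quadratic variation at most
\[
C\sum_j\int_{s_j}^{s_{j-1}}\bigl(|\psi_j\alpha_s|^2+(\tau/h_j)^2|\psi_j\alpha'_s|^2\bigr)ds .
\]
The $j$-th term has $L^{m/2}(\Omega)$ norm at most $C_L\tau\|\psi_j\|_{2,2m}^2$. We conclude by the BDG inequality.
\end{proof}

For $t\le\tau$ we set $r=0$. Then \eqref{d1} still holds, because $\omega(t)\ge\frac12$. The explicit formulas show that $r=r(t,\xi)$ has a progressively measurable version.

We record a consequence for averages. If $|Q(\xi,\eta)|\le\kappa_u(\xi-\eta)$, then
\begin{equation}\label{avg}
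\bigl\|Q\bigl(g(\bar X(t))-g(Y(t))\bigr)\bigr\|_m\lesssim\tau^{1/2}\Lambda\,(t^{-1/4}+u^{-1/4})+\omega(t).
\end{equation}
Indeed, by Step 3 it is enough to estimate $Q(\sum_ja_jr_j+ar_*)$. For the sum, use \eqref{d3} with $\psi_j=Q(\xi,\cdot)a_j$. For the last term, use the Cauchy--Schwarz inequality and the bound $\|r_*\|_{2,2m}^2\le C_L\tau\Lambda$ from \eqref{d2}. Both contributions are $\lesssim(\tau\Lambda)^{1/2}u^{-1/4}$.

\subsection{Change of noise}\label{s:rot}

Let $E_k$ be the averaging operator on dyadic intervals of length $2^{-k}$, and $P_k=E_{k+1}-E_k$ for $k\ge0$. For a dyadic interval $I$ with halves $I_\pm$, let $\chi_I=|I|^{-1/2}(\mathbf 1_{I_+}-\mathbf 1_{I_-})$.

\begin{lemma}\label{l:haar}
There are linear isometries $U_r$ of $H$, strongly continuous in $r\in H$ and with $U_0=I$, such that
\begin{align*}
|(1+r)\phi-U_r\phi|\le C\Bigl(&|r^2\phi|+\bigl(|E_0r|+E_0(r^2)\bigr)|\phi|+\sum_k|E_k(r^2)P_k\phi|\\
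&+\Bigl(\sum_k|E_kr\,P_k\phi|^2\Bigr)^{1/2}+\Bigl|\sum_kP_kr\,P_k\phi\Bigr|\Bigr)
\end{align*}
for every $\phi\in H$ with $\sum_k|P_kr\,P_k\phi|<\infty$.
\end{lemma}

From now on $r(s)$ is the field of Proposition~\ref{pr:dec} for $g=\sigma$ at time $s$. Define
\[
\langle\phi,\widehat W(t)\rangle=\int_0^t\langle U_{r(s)}\phi,dW(s)\rangle,\qquad\phi\in H.
\]
By L\'evy's characterization, $\widehat W$ is a cylindrical $(\F_t)$-Wiener process. By approximation with simple processes, $\int\langle\phi_s,d\widehat W\rangle=\int\langle U_{r(s)}\phi_s,dW\rangle$ for all square integrable progressive $\phi$.

\begin{propo}\label{pr:rot}
Let $\tau<s<t\le T$, $u=t-s$, $r=r(s)$ and $\Phi=p_u\cdot\sigma(Y(s))$. Then
\[
\mathcal N_m\bigl((1+r)\Phi-U_r\Phi\bigr)\lesssim\tau^{1/2}\Bigl(\Lambda(su)^{-1/4}+\Lambda^{1/2}u^{-1/2}\min(1,u/\tau)^{1/8}\Bigr),
\]
where $r$ acts by multiplication in the variable $\eta$.
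\end{propo}

\begin{proof}
Here $h_j,s_j,a_j,r_j,r_*$ refer to the decomposition at time $s$. Let $\Phi_j=p_u\cdot a_j$ and
\[
\beta_k=u^{-1/4}\bigl(s^{-1/4}2^{-k/2}+\min(1,2^{-k}u^{-1/2})\bigr),\qquad\gamma_k=\min(\tau^{1/2}2^{k/2},\tau^{1/4}).
\]
We have $|P_k\phi(\eta)|\le C2^k\int_{|z|\le2^{-k}}|\phi(\eta+z)-\phi(\eta)|\,dz$. Hence the $P_k$ are uniformly bounded for $\br{\cdot}_m$, and \eqref{heat}, \eqref{r1}, \eqref{f2} give
\begin{equation}\label{Phi}
\br{\Phi}_m\lesssim\beta_0,\qquad\br{P_k\Phi}_m\lesssim\beta_k,\qquad\br{P_k(\Phi-\Phi_j)}_m\lesssim(su)^{-1/4}h_j^{1/4}.
\end{equation}
Next we use \eqref{d2}, and \eqref{d3} with test functions $2^k\mathbf 1_I$, $|I|=2^{-k}$. In the norm $\|\cdot\|_{\infty,m}$ we get
\begin{equation}\label{rk}
\|r\|\le C_L\tau^{1/4},\quad\|E_kr\|\le C_L\Lambda^{1/2}\gamma_k,\quad\|E_kr_*\|\le C_L\gamma_k,\quad\|E_kr_j\|\le C_L\tau^{1/2}\min(2^{k/2},h_j^{-1/4}).
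\end{equation}
The same bounds hold with $P_k$ in place of $E_k$. Since $\sum_k\beta_k<\infty$, Lemma~\ref{l:haar} applies almost surely to $\phi=\Phi(\xi,\cdot)$. Since $\tau^{1/2}\le C\gamma_k$, its first four terms contribute
\[
\lesssim\Sigma:=\sum_k\gamma_k\beta_k+\Bigl(\Lambda\sum_k\gamma_k^2\beta_k^2\Bigr)^{1/2}.
\]

For the fifth term, let $\mathcal C$ be the set of pairs $(j,k)$ with $0\le j\le J$ and $h_j\le4^{-k}$. Write
\[
\sum_kP_kr\,P_k\Phi=\sum_k\Bigl(P_kr_*+\sum_{j:\,h_j>4^{-k}}P_kr_j\Bigr)P_k\Phi+\sum_{\mathcal C}P_kr_j\,P_k(\Phi-\Phi_j)+\sum_{\mathcal C}P_kr_j\,P_k\Phi_j .
\]
We estimate the three sums in $\br{\cdot}_m$. By \eqref{Phi} and \eqref{rk}, the first is $\lesssim\sum_k\gamma_k\beta_k$. The second is
\[
\lesssim\tau^{1/2}(su)^{-1/4}\sum_{\mathcal C}2^{k/2}h_j^{1/4}\le C\tau^{1/2}\Lambda(su)^{-1/4}.
\]
For the third, fix $(\xi,\eta)$ and let $I_k\ni\eta$ be the dyadic interval of length $2^{-k}$. The sum equals $\sum_j\langle\psi_j,r_j\rangle$, with the $\F_{s_j}$-measurable fields
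\[
\psi_j=\sum_{k:\,(j,k)\in\mathcal C}P_k\Phi_j(\xi,\eta)\,\chi_{I_k}(\eta)\,\chi_{I_k}.
\]
Put $c_k=\|P_k\Phi_j(\xi,\eta)\|_{L^{2m}(\Omega)}$ for these $k$. Then
\[
\|\psi_j\|_{2,2m}^2\le\sum_{k,k'}c_kc_{k'}2^{\min(k,k')}\le C\sum_k2^kc_k^2 .
\]
By \eqref{d3}, the third sum has norm at most $C_L(\sum_{\mathcal C}\tau2^k\br{P_k\Phi_j}_{2m}^2)^{1/2}$. On $\mathcal C$ we have $\tau2^k=\gamma_k^2$, and $\br{P_k\Phi_j}_{2m}\lesssim\beta_k$ by \eqref{Phi}. So this sum is $\lesssim\Sigma$.

It remains to bound $\Sigma$. The sequence $\gamma_k2^{-k/2}$ has sum at most $C\tau^{1/2}\Lambda$, and sum of squares at most $C\tau\Lambda$. Using $\gamma_k\le\tau^{1/2}2^{k/2}$ and $\gamma_k\le\tau^{3/8}2^{k/4}$, we also get
\[
\sum_k\gamma_k\min(1,2^{-k}u^{-1/2})\le C\tau^{1/2}u^{-1/4}\min(1,u/\tau)^{1/8}.
\]
These three bounds give the result.
\end{proof}

\subsection{Control of the residual}

Define
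\[
\mathcal R(t)=Y(t)-e^{tA}x-\int_0^tp_{t-s}G(Y(s))\,ds-\int_0^t\langle p_{t-s}\cdot\sigma(Y(s)),d\widehat W(s)\rangle .
\]
We claim that
\begin{equation}\label{res}
\|\mathcal R(t)\|_m\lesssim\tau^{1/2}(\Lambda+t^{-1/4}).
\end{equation}
Write $u=t-s$. The drift part of $\mathcal R(t)$ is $\int_0^tp_u\bigl(G(\bar X(s))-G(Y(s))\bigr)ds$. Apply \eqref{avg} to $g=F_1$ and $g=F_2$, and use \eqref{heat} and $\omega(s)\le(\tau/s)^{1/2}$. The norm of this part is
\[
\lesssim\tau^{1/2}\int_0^tu^{-1/2}\bigl(\Lambda s^{-1/4}+\Lambda u^{-1/4}+s^{-1/2}\bigr)ds\le C\tau^{1/2}\Lambda .
\]
The stochastic part is the integral against $dW(s)$ of
\[
p_u\cdot\bigl[\sigma(\bar X(s))-\sigma(Y(s))(1+r(s))\bigr]+\bigl[(1+r(s))\Phi-U_{r(s)}\Phi\bigr],\qquad\Phi=p_u\cdot\sigma(Y(s)).
\]
The second bracket vanishes for $s\le\tau$. We apply \eqref{bdg}, \eqref{d1} and Proposition~\ref{pr:rot}. Then \eqref{res} follows from
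\[
\int_0^t(su)^{-1/2}ds=\pi,\qquad\int_0^tu^{-1/2}\omega(s)^2ds\le C\tau t^{-1/2},\qquad\int_0^T\min(1,u/\tau)^{1/4}\frac{du}u\le C\Lambda .
\]

\subsection{Conclusion of the proof}

Inequality \eqref{stab} holds with $e=Y-\widehat X$ and $f=\mathcal R$. So \eqref{c1} follows from \eqref{mom}, \eqref{res} and the singular Gronwall lemma.

In \eqref{c2} we may now replace $\widehat X(T)$ with $Y(T)$. The second term is bounded by \eqref{avg}, with $u=1$ and $Q(\xi,\eta)=\psi(\eta)/8$. For the first term we use \eqref{r3}. Let $u=T-s$ and let $d_i$ be the eigenvalues of $d_{T,s}$. Lemma~\ref{l:ker} gives $\sup_i|d_i|\le C\omega(u)$ and $\sum_id_i^2\le C\omega(u)^2u^{-1/2}$. Splitting the sum at $i=u^{-1/2}$, we obtain
\[
\sum_i\lambda_i^{-1/2}d_i^2\,|\sigma(\bar X(s))e_i|^2\le C\omega(u)^2\log(2+1/u)\,|\sigma(\bar X(s))|^2 .
\]
Since $\int_0^T\omega(u)^2\log(2+1/u)\,du\le C\tau\Lambda$, the BDG inequality in $H$ concludes the proof.\qed

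\subsection{Proof of the auxiliary lemmas}\label{s:aux}

\begin{proof}[Proof of Lemma~\ref{l:reg}]
The bound on $Y(t)$ follows from \eqref{Y}. Let $h=t-s$. By \eqref{heat}, for $l\le1$,
\begin{gather*}
|\partial_\eta^l(p_{u+h}-p_u)|\le Cu^{-l/2}\min(1,h/u)(\kappa_u+\kappa_{u+h}),\\
|\partial_\eta^l(p_u(\xi+z,\eta)-p_u(\xi,\eta))|\le Cu^{-l/2}\min(1,|z|u^{-1/2})\bigl(\kappa_u(\xi-\eta)+\kappa_u(\xi+z-\eta)\bigr).
\end{gather*}
Integrating in $u$ and using \eqref{bdg}, we find that both integrals in \eqref{Y} have time increments $\lesssim h^{1/4}$ and space increments $\lesssim|z|^{1/2}$. For $e^{tA}x$, the time increment is $\lesssim\min(1,h/s)\le2h/t$, and the space increment at time $t$ is $\lesssim\min(1,|z|t^{-1/2})$. This gives \eqref{r1}.

Now subtract \eqref{Y} from \eqref{mildX} and use Lemma~\ref{l:ker}. The initial terms differ by $\lesssim\omega(t)$: their difference is $d_{t,0}x$ if $t\ge\tau$, and the bound is trivial otherwise. The drift terms differ by $\lesssim\int_0^T\omega(u)u^{-1/2}du\le C\tau^{1/2}$. This gives \eqref{r3}. The stochastic integral in \eqref{r3} is $\lesssim\tau^{1/4}$, so $\|\bar X(s)-Y(s)\|_m\lesssim\omega(s)^{1/4}$. As $\omega(s)\le(\tau+t-s)/t$, \eqref{r2} follows from \eqref{r1}.
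\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:freeze}]
Write $u=t-s$. For $s\in(s_j,s_{j-1})$ we have $\omega(u)\le2\tau/h_j$. So \eqref{f1} follows from \eqref{bdg}, \eqref{heat} and Lemma~\ref{l:ker}. The first bound in \eqref{f2} follows from \eqref{r1}. Together with \eqref{r2}, it gives $\|\sigma(\bar X(s,\cdot+z))-a_j\|_m\lesssim t^{-1/4}(h_j+z^2)^{1/4}$ for $s\in[s_j,t]$. Hence
\[
\bigl\llbracket(\kappa_u+\kappa_{u+\tau})(\xi-\eta)\,\bigl(\sigma(\bar X(s,\eta))-a_j(\xi)\bigr)\bigr\rrbracket_m\lesssim t^{-1/4}(h_j/u)^{1/4}.
\]
The variable $a_j(\xi)$ is $\F_{s_j}$-measurable, so it can be moved inside the integrals defining $V_j$ and $Z_j$. By \eqref{bdg}, the stochastic part of $Y(t)-y_j-a_jV_j$ is then $\lesssim t^{-1/4}h_j^{1/2}$. Its drift part is $\lesssim h_j^{1/2}$, and \eqref{f2} is proved. In the same way, $\|\Xi_j-a_jZ_j\|_m\lesssim t^{-1/4}\tau h_j^{-1/2}$. The field $(a-a_j)Z_j$ obeys the same bound. Summing over $j$ and using \eqref{r3} gives \eqref{f3}.
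\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:haar}]
Let $w=1+\max(-\frac12,\min(r,\frac12))$ and $\mu=w^2d\eta$. Then $|1+r-w|\le r^2$, $w^2=1+2r+O(r^2)$ and $|w^2-1|\le3|r|$ pointwise. Let $\chi_I^\mu$ be supported in $I$ and equal to $\pm\bigl(\mu(I_\mp)/(\mu(I)\mu(I_\pm))\bigr)^{1/2}$ on $I_\pm$. These functions, together with the constant $|w|^{-1}$, are orthonormal in $L^2(\mu)$. Thus
\[
U_r1=w/|w|,\qquad U_r\chi_I=w\chi_I^\mu
\]
defines an isometry of $H$. The image of each basis vector is continuous in $r$, which gives strong continuity.

The ratios $\mu(I_\pm)/|I_\pm|$ lie in $[\frac14,\frac94]$. Taylor's formula in these two ratios and Jensen's inequality give, for $|I|=2^{-k}$,
\[
\chi_I^\mu=\chi_I\bigl(1-E_kr-2P_kr+O(E_k(r^2))\bigr),\qquad|w|^{-1}=1-E_0r+O(E_0(r^2)),
\]
with absolute constants. Expanding $\phi$ in the Haar basis, we obtain
\[
\phi-w^{-1}U_r\phi=\bigl(E_0r+O(E_0(r^2))\bigr)E_0\phi+\sum_k\bigl(E_kr+2P_kr+O(E_k(r^2))\bigr)P_k\phi .
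\]
The function $E_kr\,P_k\phi$ lies in the range of $P_k$, so these functions are orthogonal. It remains to multiply by $w\le\frac32$ and to add $(1+r-w)\phi$.
\end{proof}

\section{Proof of Theorem~\ref{th:weak}}\label{s:weak}

Since $\widehat X$ and $X$ have the same law, the weak error equals
\[
\E\bigl[\varphi(\widehat X(T))-\varphi(Y(T))\bigr]+\E\bigl[\varphi(Y(T))-\varphi(X_N)\bigr].
\]
By \eqref{c1} and H\"older's inequality, the first term is at most $CC_\varphi(1+|x|_{L^q})^{K+1}\tau^{1/2}\Lambda$ in absolute value.

For the second term we use the decomposition at $t=T$. Here $O(\cdot)$ includes a factor $CC_\varphi(C_LM_{m'})^{K+2}$, for a sufficiently large $m'$. By Taylor's formula, \eqref{r2} and \eqref{r3},
\[
\E\bigl[\varphi(X_N)-\varphi(Y(T))\bigr]=\sum_{j=0}^J\E\bigl[D\varphi(Y(T))\,\Xi_j\bigr]+O(\tau^{(1+\theta)/4}).
\]
As $\E[\Xi_j\mid\F_{s_j}]=0$, we may replace $D\varphi(Y(T))$ by $D\varphi(Y(T))-D\varphi(Y(s_j))$ in the $j$-th term. By \eqref{r1} and \eqref{f1}, that term is $O(\tau h_j^{(\theta-3)/4})$. The series is geometric and $h_0>\tau$, so
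\begin{equation}\label{last}
|\E\varphi(X_N)-\E\varphi(Y(T))|\le CC_\varphi(C_LM_{m'})^{K+2}\tau^{(1+\theta)/4}.
\end{equation}
We conclude with \eqref{mom}, noting that $\tau^{1/2}\Lambda\le C\tau^{(1+\theta)/4}$ when $\theta<1$.\qed

\section{Proof of Theorem~\ref{th:burgers}}\label{s:burg}

For $R\ge1$, let $F_i^R(z)=F_i(\max(-R,\min(z,R)))$, and let $G^R$ be the corresponding drift. These functions satisfy Assumption~\ref{a:burg} with the same $c_0$. Together with $\sigma$, they are bounded by $L=CR^{c_0+1}$ and $L$-Lipschitz. We will take $R$ to be a power of $\Lambda$. Estimates \eqref{res} and \eqref{last} are polynomial in $L$, so the main task is to avoid the Gronwall lemma used for \eqref{c1}. Constants may now depend on $x$ and $\varphi$, but not on $R$.

\subsection{A priori bounds}

\begin{lemma}\label{l:apriori}
Let $w$ be a bounded measurable function on $[0,T]\times(0,1)$, and let $v$ be the mild solution of $\partial_tv=Av+G^R(v+w)$, $v(0)=x$. Then $\sup|v|\le Cb^{c_1}$, where $b=2+\sup|w|$, and $C$ and $c_1\ge1$ do not depend on $R$ or $w$.
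\end{lemma}

\begin{proof}
The function $v$ is bounded and belongs to $L^2(0,T;H^1_0)$, with $\partial_tv\in L^2(0,T;H^{-1})$. Let $f$ be smooth, even and convex. Since $\int f''(v)F_2^R(v)\partial_\xi v\,d\xi=0$, the chain rule and Young's inequality give
\[
\frac d{dt}\int f(v)+\frac12\int f''(v)(\partial_\xi v)^2\le\frac12\int f''(v)\bigl(F_2^R(v+w)-F_2^R(v)\bigr)^2+\int|f'(v)|\bigl(c_0|v|+|F_1^R(w)|\bigr).
\]
Pointwise, $|F_2^R(v+w)-F_2^R(v)|\le Cb^2(1+|v|)$ and $|F_1^R(w)|\le Cb^c$.

For $f(z)=\sqrt{1+z^2}$, the right-hand side is at most $Cb^c+c_0\int f(v)$. Thus $\sup_t|v|_{L^1}\le Cb^c$.

For $f(z)=z^{2p}$ with $p=1,2,4,\dots$, we use $\int v^{2p}\le|v|_{L^p}^p|\partial_\xi(v^p)|$ and get
\[
\frac d{dt}|v|_{L^{2p}}^{2p}+|\partial_\xi(v^p)|^2\le Cb^c\bigl(1+|v|_{L^p}^p|\partial_\xi(v^p)|\bigr).
\]
Young's inequality and induction show that each $\sup_t|v|_{L^p}$, $p<\infty$, is bounded by a polynomial in $b$. Finally, the mild formula gives
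\[
|v(t)|_{L^\infty}\le|x|_{L^\infty}+C\int_0^t(t-s)^{-3/4}\bigl(|F_1^R(v+w)|_{L^2}+|F_2^R(v+w)|_{L^2}\bigr)ds\le Cb^{c_1}.\qedhere
\]
\end{proof}

Let $w$ be a stochastic convolution with kernel $p$ and an integrand bounded by $\sup|\sigma|$. Its increments are sub-Gaussian, with variance parameter $C(|\xi-\xi'|+|t-t'|^{1/2})$. By chaining,
\begin{equation}\label{tail}
\mathbb P(\sup|w|>y)\le Ce^{-y^2/C}.
\end{equation}
For the kernel $\bar p$, the space increments at each grid time have variance parameter at most $C\sum_i\lambda_i^{-1}(e_i(\xi)-e_i(\xi'))^2\le C|\xi-\xi'|$. So \eqref{tail} holds for this kernel with an additional factor $N$.

Let $X^R$ solve the truncated equation, and apply Lemma~\ref{l:apriori} with $w$ its stochastic convolution. All moments of $\sup|X^R|$ are then bounded uniformly in $R$. The processes $X^R$ agree until they leave $[-R,R]$, so they define the unique solution $X$ with bounded paths, and $\sup|X|$ has all moments. For $F_1$ of linear growth, well-posedness goes back to \cite{G}.

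\subsection{Stability with polynomial constants}

Let $X^y$ be the solution of the truncated equation starting from $y\in L^q$, and $e=X^y-X^{y'}$. The classical $L^1$ contraction for scalar conservation laws takes the form
\begin{equation}\label{L1}
\E|e(t)|_{L^1}\le e^{c_0t}|y-y'|_{L^1}.
\end{equation}
To prove it, first project the noise on $e_1,\dots,e_n$. The solutions are then variational solutions, in $L^2(\Omega\times(0,T);H_0^1)$. It\^o's formula \cite{K} applies to $\int f(e)\,d\xi$, where $f(z)=\sqrt{\delta^2+z^2}-\delta$. Note that $z^2f''(z)\le\delta$. The Laplacian and the flux together contribute at most
\[
\int f''(e)\bigl(-(\partial_\xi e)^2+L|e\,\partial_\xi e|\bigr)d\xi\le L^2\delta/4 .
\]
The It\^o correction is at most $nL^2\delta$, and $F_1^R$ contributes at most $c_0|e|_{L^1}$. Take expectations and let $\delta\to0$ to get \eqref{L1} for the projected noise. As $n\to\infty$, the solutions converge in $L^2(\Omega;H)$ at each time, by the It\^o isometry, dominated convergence and the Gronwall lemma. This proves \eqref{L1}.

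Let $n_0=\lceil C_2L^4\rceil$ and $\ell=T/n_0$, with $C_2$ large. On $(0,\ell]$ the last term of \eqref{stab} can be absorbed, because $\int_0^t(s(t-s))^{-1/2}ds=\pi$. For any $e,f$ as in \eqref{stab}, this gives
\begin{equation}\label{short}
\sup_{t\le\ell}t^{1/4}\|e(t)\|_m\le2\sup_{t\le\ell}t^{1/4}\|f(t)\|_m .
\end{equation}
The same holds with $q=2$. The operator $e^{tA}$ maps $L^1$ to $L^2$, and $L^2$ to $L^q$, with norms at most $Ct^{-1/4}$. Use \eqref{L1} up to time $t-\ell$, and then \eqref{short} on two intervals of length $\ell/2$. By the Markov property,
\begin{equation}\label{smooth}
\E|X^y(t)-X^{y'}(t)|_{L^q}\le C\ell^{-1/2}|y-y'|_{L^1},\qquad\ell\le t\le T.
\end{equation}

Now let $\bar X,Y,\widehat W,\mathcal R$ and $\widehat X^R$ be the objects of Section~\ref{s:coup} for the truncated coefficients. Let $X^{(i)}$ solve the truncated equation driven by $\widehat W$, starting from $Y(i\ell)$ at time $i\ell$. The process $Y$ satisfies the same equation up to the term $\mathcal R(t)-e^{(t-i\ell)A}\mathcal R(i\ell)$. By \eqref{res} and $\mathcal R(0)=0$, this term has norm at most $C_L\tau^{1/2}\Lambda(t-i\ell)^{-1/4}$ for $0<t-i\ell\le\ell$. So \eqref{short} gives
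\[
\|X^{(i+1)}((i+1)\ell)-X^{(i)}((i+1)\ell)\|_m\le C_L\tau^{1/2}\Lambda .
\]
Write $Y(T)-\widehat X^R(T)=\sum_{i<n_0}(X^{(i+1)}(T)-X^{(i)}(T))$. Apply \eqref{smooth}, conditionally on $\F_{(i+1)\ell}$, to every term except the last. Since $n_0$ and $\ell^{-1}$ are polynomial in $L$, we obtain
\begin{equation}\label{poly}
\E|Y(T)-\widehat X^R(T)|_{L^q}\le C_L\tau^{1/2}\Lambda .
\end{equation}

\subsection{Conclusion of the proof}

It is enough to treat large $N$. Take $R=C_1\Lambda^{c_1}$. Let $\Omega_N$ be the event that the stochastic convolutions in $\widehat X^R$, $Y$ and $\bar X$ are all bounded by $\Lambda$. By \eqref{tail}, $\mathbb P(\Omega_N^c)\le CNe^{-\Lambda^2/C}$, which decays faster than any power of $N$.

Let $v$ be $Y$ minus its stochastic convolution, and $w=\bar X-v$. Then $\partial_tv=Av+G^R(v+w)$. On $\Omega_N$, \eqref{mildX} and Lemma~\ref{l:ker} give
\[
\sup|w|\le2|x|_{L^\infty}+CL\tau^{1/2}+\Lambda\le2\Lambda
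\]
for large $N$. Apply Lemma~\ref{l:apriori} to this pair and to $\widehat X^R$. If $C_1$ is large enough, the processes $\bar X$, $Y$ and $\widehat X^R$ stay in $(-R,R)$ on $\Omega_N$. On this event the truncation is inactive, so $\bar X(T)=X_N$, and $\widehat X^R$ coincides with the solution $\widehat X$ of the original equation driven by $\widehat W$. By \eqref{poly},
\[
\E\bigl[|\varphi(\widehat X(T))-\varphi(Y(T))|\mathbf 1_{\Omega_N}\bigr]\le CR^KC_L\tau^{1/2}\Lambda .
\]
By \eqref{last}, $|\E\varphi(Y(T))-\E\varphi(\bar X(T))|\le CL^c\tau^{1/2}$.

Finally, the variables $\varphi(\widehat X(T))$, $\varphi(Y(T))$, $\varphi(\bar X(T))$ and $\varphi(X_N)\mathbf 1_{|X_N|_{L^q}\le N}$ have second moments at most polynomial in $N$. Their contributions on $\Omega_N^c$ are therefore $O(N^{-1})$. The same is true of $\varphi(X_N)$ if $\varphi$ is bounded. Since $L\le C\Lambda^c$, the theorem follows.\qed

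\section{Proofs of Propositions~\ref{pr:lower} and~\ref{pr:kolm}}\label{s:opt}

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
In the basis $(e_i)$, both $X(T)$ and $X_N$ have independent centred Gaussian coordinates. Their variances are
\[
v_i=\frac{1-e^{-2\lambda_iT}}{2\lambda_i},\qquad v_i'=\frac{1-(1+\tau\lambda_i)^{-2N}}{\lambda_i(2+\tau\lambda_i)}\le\frac{2v_i}{2+\tau\lambda_i}.
\]
Let $\Pi$ be the projection on the modes with $\tau\lambda_i\ge2$, and $\varphi_N(y)=|\Pi y|^{1+\theta}$. For these modes $v_i'\le v_i/2$, so $\E\varphi_N(X_N)\le2^{-1/2}\E\varphi_N(X(T))$. Moreover $\E|\Pi X(T)|^2\ge c\tau^{1/2}$. The equivalence of Gaussian moments gives the first claim. The claim for $|\cdot|^2$ follows because $v_i'\le v_i$ for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:kolm}]
In both cases $\mathcal P_T\varphi(0)=0$. Let $x=e_n/2$ with $n\ge2$, and $f(t)=\|X(t)\|_{\infty,4}^2$. The coefficients vanish at $0$, so
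\[
f(t)\le Ce^{-2\lambda_nt}+C\int_0^t(t-s)^{-1/2}f(s)\,ds .
\]
It follows that $f\le C$, that $\int_0^Tf\le C/\lambda_n$, and that $\|X(s)-e^{sA}x\|_{\infty,4}\le Cs^{1/4}$. Consider the martingale
\[
\mathcal M_t=\int_0^te^{\lambda_1s}\langle\sin(X(s))e_1,dW(s)\rangle .
\]
The BDG inequality gives $\E\mathcal M_t^4\le C\lambda_n^{-2}$. For $s\le1/\lambda_n$ we have $|\sin(e^{sA}x)e_1|\ge c|e_ne_1|=c$. Hence $\E\mathcal M_t^2\ge c/\lambda_n$ for $t\ge T/2$ and large $n$. By H\"older's inequality, $\E|\mathcal M_t|\ge c\lambda_n^{-1/2}$ for such $t$ and $n$.

In case (b), $e^{\lambda_1T}\mathcal P_T\varphi(x)=\E|\mathcal M_T|$, and we are done. In case (a), $e^{\lambda_1t}\langle X(t),e_1\rangle=\mathcal M_t+\mathcal A_t$, where $\mathcal A_t=\int_0^te^{\lambda_1s}\langle F_1(X(s)),e_1\rangle ds$ is nondecreasing. Since $e_1\ge0$,
\[
\mathcal A_T\ge\int_0^T|\mathcal M_s+\mathcal A_s|\,ds\ge\int_0^T|\mathcal M_s|\,ds-T\mathcal A_T .
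\]
Therefore $e^{\lambda_1T}\mathcal P_T\varphi(x)=\E\mathcal A_T\ge c\lambda_n^{-1/2}$.
\end{proof}

\end{document}
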